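\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\w}{\mathfrak w}
\newcommand{\oo}{\mathfrak o}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sH}{\mathscr H}
\newcommand{\sF}{\mathscr F}
\newcommand{\rL}{\mathrm L}
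\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\nl}[1]{\lVert #1\rVert_{1,\lambda}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{$t(\log t)^{\frac23}$ - superdiffusivity for occupation times\\ of the 2d asymmetric exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The occupation time of a site in the stationary two-dimensional asymmetric simple exclusion process at density $\frac12$,
\[
\Gamma_t=\int_0^t\big(\eta_s(0)-\tfrac12\big)\,\dd s\,,
\]
was shown to be superdiffusive in [S. Sethuraman, J. Stat. Phys., 2006], and its variance has been conjectured to be of order $t(\log t)^{2/3}$. We prove this conjecture for every irreducible finite range jump kernel with non-zero drift. The bounds hold for the variance itself and match up to a constant factor. We also prove that the normalised occupation time converges to Brownian motion, and we compute the exact prefactor of the variance when all asymmetric jumps are parallel. The proof carries the iterative resolvent estimates of [D. De Gaspari and L. Haunschmid-Sibitz, Electron. J. Probab., 2024] from the stochastic Burgers equation over to a nested family of low momentum subspaces for the exclusion process.
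\end{abstract}

\tableofcontents

\section{Introduction}

We consider the simple exclusion process on $\Z^d$, whose generator acts on local functions by
\begin{equation}\label{eq:gen}
\cL f(\eta)=\sum_{x,y\in\Z^d}p(y-x)\,\eta(x)\big(1-\eta(y)\big)\big(f(\eta^{x,y})-f(\eta)\big)\,.
\end{equation}
Here $\eta\in\{0,1\}^{\Z^d}$, the configuration $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged, and $p\ge0$ is a kernel with $p(0)=0$ whose support is finite and generates the group $\Z^d$. The Bernoulli product measure $\nu_\rho$ of any density $\rho\in(0,1)$ is invariant, and we start the process from it. Our subject is the fluctuations of the time during which the origin is occupied. They depend on $d$, on $\rho$ and on the drift $\w=\sum_yp(y)y$.

For the symmetric nearest neighbour process, Kipnis \cite{Kip87} found Gaussian fluctuations with variance of order $t^{3/2}$, $t\log t$ and $t$ in dimension $1$, $2$ and $d\ge3$ respectively; see \cite{GYZ26} for recent work on reversible non-gradient models. Suppose from now on that $\w\ne0$. In dimension $d\geq3$ the occupation time is diffusive at all densities \cite{SVY00,Set00}. In dimensions $1$ and $2$ it is diffusive if $\rho\neq\frac12$ \cite{SS03,Ber04}, because density fluctuations are then swept away from the origin at velocity $(1-2\rho)\w$. For $d=1$ and $\rho=\frac12$, which we do not treat, superdiffusivity was proved in \cite{Ber04}.

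In dimension $d\ge 2$ this leaves the single case $d=2$, $\rho=\frac12$, where the variance is conjectured to be of order $t(\log t)^{2/3}$, see \cite{Set06,BGS16}. Sethuraman \cite{Set06} proved, in the sense of Laplace transforms, the lower bound $t\log\log t$, and the lower bound $t(\log t)^{1/2}$ if the asymmetry is along a coordinate axis. Comparison with the symmetric process gives the upper bound $t\log t$. We are not aware of better bounds, or of a limit theorem.

Much more is known about the bulk diffusivity, for which \cite{BKS85} predicted $(\log t)^{2/3}$ growth. Its divergence was proved in \cite{LQSY04}, and Yau \cite{Yau04} obtained the exponent up to diverging corrections. For the stochastic Burgers equation, De Gaspari and Haunschmid-Sibitz \cite{DH24} found a simpler iteration with smaller corrections. Sharp asymptotics and a Gaussian scaling limit for that equation followed in \cite{CMT25}. Recently Moulard \cite{Mou26} proved the corresponding results for the exclusion process with uniaxial asymmetry, together with a central limit theorem for the second class particle.

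These theorems do not determine the variance of the occupation time. That variance is governed by the probability that the second class particle is exactly at the origin, which is controlled neither by its second moment nor by its weak limit. In Fourier variables, one has to integrate the resolvent with Laplace parameter $\lambda$ over all wave numbers $k$. The bulk diffusivity and the scaling limit concern $|k|^2\le\lambda|\log\lambda|^C$, and these wave numbers contribute only $O(\log|\log\lambda|)$. The main contribution comes from $|k|^2\gg\lambda$.

The paper is organised as follows. Subsection~\ref{se:results} states the results. Section~\ref{se:prelim} describes the generator in the chaos decomposition, and Section~\ref{se:trunc} expresses the variance through a finite continued fraction of operators. This fraction is estimated in Section~\ref{se:iter}, and the theorems are proved in Section~\ref{se:main}. Appendix~\ref{ap:repl} contains the removal of the exclusion constraint and the evaluation of an integral. Appendix~\ref{ap:heur} compares our constant with that of \cite{Mou26} and is not used in the proofs.

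\subsection{Occupation time and main results}\label{se:results}

In the rest of the paper $d=2$, $\w\ne0$ and $\nu=\nu_{1/2}$. We write $\mathbf P$ and $\mathbf E$ for the law and expectation of the process started from $\nu$, and set
\[
\Gamma_t=\int_0^t\big(\eta_s(0)-\tfrac12\big)\dd s\,,\qquad v(t)=\mathbf E\,\Gamma_t^2\,,\qquad Q=\sum_{y\in\Z^2}p(y)\det(\w,y)^2>0\,.
\]
As in \cite{Mou26}, the kernel is called \emph{uniaxial} if $p(y)=p(-y)$ for all $y\notin\mathbb R\w$.

\begin{theorem}\label{th:var}
There is a constant $C=C(p)$ such that, for all $t\ge2$,
\[
C^{-1}\,t(\log t)^{\frac23}\le v(t)\le C\,t(\log t)^{\frac23}\,.
\]
If $p$ is uniaxial, then
\begin{equation}\label{eq:const}
\lim_{t\to\infty}\frac{v(t)}{t(\log t)^{\frac23}}=\frac14\Big(\frac{9}{\pi^2Q}\Big)^{\frac13}.
\end{equation}
\end{theorem}

The second theorem does not require $p$ to be uniaxial. For a local function $f$, let $\bar f(\rho)=\int f\,\dd\nu_\rho$.

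\begin{theorem}\label{th:clt}
As $T\to\infty$, the process $(\Gamma_{Tt}/\sqrt{v(T)})_{t\ge0}$ converges in law in $C([0,\infty))$ to a standard Brownian motion $(B_t)_{t\ge0}$. More generally, if $f$ is local and $\bar f(\frac12)=0$, then
\[
\Big(\frac1{\sqrt{v(T)}}\int_0^{Tt}f(\eta_s)\,\dd s\Big)_{t\ge0}\ \Longrightarrow\ \big(\bar f'(\tfrac12)B_t\big)_{t\ge0}\,,
\]
and the variances converge for each $t$.
\end{theorem}

We identify the prefactor only for uniaxial kernels. For other kernels the asymmetric jumps should also change the diffusivity orthogonal to $\w$ by a finite amount, so we do not expect \eqref{eq:const} to hold with this value of $Q$.

\subsection{Sketch of the proofs}

We first show that $2v(t)/t$ equals a matrix element $G(1/t)$ of the resolvent, up to an error $O(\log\log t)$. Following \cite{LQSY04,Yau04}, truncating the generator in degree turns $G$ into a continued fraction. To estimate it we use the main idea of \cite{DH24}. At each level, the diagonal terms produce a power of a logarithm times the Laplacian in direction $\w$, and the exponent is updated by $\theta\mapsto1-\theta/2$. The off-diagonal terms are bounded separately, by the full Laplacian.

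We add two observations to this scheme. First, the bound in degree $n$ is only needed for momenta $|k|^2\le e^{-z_n}$, with $z_n$ large. In such a window the exclusion constraint is negligible, and the constant in the off-diagonal estimate is small. The windows must shrink as the degree decreases, roughly at the rate $z_n\gg z_{n+1}^{3/2}$, while the error in the exponent is halved at each step. Since $\frac32<2$, the exponent converges before the windows become too small. Second, a constant lost in degree $n$ enters the final bound with a power of order $2^{-n}$, so that losses as large as $e^{Cn^2}$ are harmless. A different asymptotically sharp treatment of the exclusion constraint, by comparison with the Burgers generator, is given in \cite{Mou26}. No estimate from \cite{CMT25,Mou26} is used here.

For Theorem~\ref{th:clt} we use that past and future increments of $\Gamma$ are positively correlated, as in \cite{Kip86,Set00}, and the inequalities of Newman and Wright \cite{New80,NW82}. The usual central limit theorem for such increments requires $v(t)=O(t)$. In its place we cut $[0,T]$ into about $\log T$ blocks. This number is small enough for the correlations between blocks to be negligible, and large enough for a crude fourth moment bound to give Lyapunov's condition.

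\section{Preliminaries}\label{se:prelim}

\subsection{Notation}

The constants $c,C>0$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $p$ unless we say otherwise. We put
\[
s(y)=\tfrac12\big(p(y)+p(-y)\big),\qquad a(y)=\tfrac12\big(p(y)-p(-y)\big),\qquad D_0=\sum_ys(y)\,yy^{\mathsf T},
\]
so that $|a|\le s$ and $\w=\sum_ya(y)y$. Two sites are \emph{neighbours} if their difference lies in $\supp s$. We set $\varkappa=0$ if $p$ is uniaxial and $\varkappa=1$ otherwise.

Let $\T=(\mathbb R/2\pi\Z)^2$. Integrals over $\T^n$ are taken with respect to the Haar probability measure. For $k\in\T$, the quantities $|k|$ and $\w\cdot k$ refer to the representative in $[-\pi,\pi)^2$. For $k=k_{1:n}\in\T^n$ let
\[
|k|^2=\sum_i|k_i|^2,\qquad\omega(k)=\sum_i\sum_ys(y)\big(1-\cos (k_i\cdot y)\big),\qquad\omega^{\w}(k)=\sum_i(\w\cdot k_i)^2 .
\]
Since $\supp s$ generates $\Z^2$, we have $\omega(k)\asymp|k|^2$. A hat over an index, as in $k_{\hat\imath}$, means that this entry is deleted. Given $\lambda\in(0,\frac12)$ and $z\in[1,\infty]$, we write
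\[
\Lambda=|\log\lambda|\,,\qquad\rL(k)=-\log\big(\lambda+|k|^2\big)\,,\qquad P_z(k)=\mathbf 1_{\{\rL(k)\ge z\}}\,.
\]
In particular $P_\infty=0$. A function of $k$ and the corresponding Fourier multiplier are denoted by the same symbol.

\subsection{Chaos Decomposition}

Let $\sigma_x=2\eta(x)-1$. The products $\sigma_B=\prod_{x\in B}\sigma_x$ over finite sets $B\subset\Z^2$ form an orthonormal basis of $L^2(\nu)$. Hence $L^2(\nu)=\bigoplus_{n\ge0}\sH_n$, where $\sH_n$ is spanned by the $\sigma_B$ with $|B|=n$. We identify $\sum_{|B|=n}\varphi(B)\sigma_B$ with $\varphi$, and also view $\varphi$ as a symmetric function on
\[
\mathcal X_n=\{x\in(\Z^2)^n:\ x_i\ne x_j\text{ for }i\neq j\}\,.
\]
Let $\sF_n$ be the space of real symmetric square summable functions on all of $(\Z^2)^n$. On both spaces the scalar product is $\frac1{n!}$ times the sum over the respective domain. With $\widehat\psi(k)=\sum_x\psi(x)e^{-\ii k\cdot x}$, we have $\|\psi\|^2=\frac1{n!}\int|\widehat\psi|^2\dd k$ on $\sF_n$.

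We denote by $\cR:\sF_n\to\sH_n$ the restriction to $\mathcal X_n$. A right inverse $\cE:\sH_n\to\sF_n$ is constructed in Lemma~\ref{le:ext}. For $n=1$ both maps are the identity.

\subsection{The Generator}

We use the following standard facts \cite{Lig85,KLO12}. Local functions form a core for $\cL$ in $L^2(\nu)$. The adjoint $\cL^*$ generates the time reversed process, which is the exclusion process with kernel $p(-\,\cdot)$. Two exclusion processes with ordered initial configurations can be coupled so that they remain ordered.

\begin{lemma}\label{le:gen}
On local functions $\cL=\cL_0+\cA_+-\cA_+^*$, where $\cL_0:\sH_n\to\sH_n$ and $\cA_+:\sH_n\to\sH_{n+1}$ are the bounded operators
\[
\cL_0\varphi(B)=\sum_{x\in B,\,y\notin B}s(y-x)\big(\varphi(B^{x,y})-\varphi(B)\big),\qquad
\cA_+\varphi(B)=\sum_{x,y\in B}a(y-x)\,\varphi(B\setminus y)\,,
\]
and $B^{x,y}$ is the image of $B$ under the transposition of $x$ and $y$.
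\end{lemma}

\begin{proof}
If $\eta(x)\ne\eta(y)$, the pair $\{x,y\}$ is exchanged at rate $s(y-x)+\frac12a(y-x)(\sigma_x-\sigma_y)$. For $x\in B$ and $y\notin B$, the exchange adds $\sigma_{B\setminus x}(\sigma_y-\sigma_x)$ to $\sigma_B$. Since $\frac12(\sigma_x-\sigma_y)(\sigma_y-\sigma_x)=\sigma_x\sigma_y-1$,
\[
\cL\sigma_B=\sum_{x\in B,\,y\notin B}\Big[s(y-x)(\sigma_{B^{x,y}}-\sigma_B)+a(y-x)(\sigma_{B\cup y}-\sigma_{B\setminus x})\Big].
\]
The part which lowers the degree equals $-\cA_+^*$, because $\sum_{y\notin B}a(y-x)=\sum_{y\in B}a(x-y)$.
\end{proof}

For $\lambda\ge0$ we set $\nl\varphi^2=\la\varphi,(\lambda-\cL_0)\varphi\ra$ on $\sH_n$ and $\nl\psi^2=\la\psi,(\lambda+\omega)\psi\ra$ on $\sF_n$. Let $\nabla_{i,y}$ be the increment under $x_i\mapsto x_i+y$. Then
\begin{equation}\label{eq:dir}
\nl\psi^2=\frac1{n!}\sum_x\Big(\lambda\psi(x)^2+\frac12\sum_{i,y}s(y)\big(\nabla_{i,y}\psi(x)\big)^2\Big),
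\end{equation}
and $\nl{\cR\psi}^2$ is the part of this sum which only involves points of $\mathcal X_n$. In particular $\nl{\cR\psi}\le\nl\psi$.

The counterpart of $\cA_+$ without the exclusion constraint is the operator $\cB:\sF_n\to\sF_{n+1}$ given by
\begin{equation}\label{eq:B}
\cB\psi(x)=\sum_{i<j}a(x_j-x_i)\big(\psi(x_{\hat\jmath})-\psi(x_{\hat\imath})\big)\,.
\end{equation}
It satisfies $\cA_+\cR=\cR\cB$ and
\begin{equation}\label{eq:Bhat}
\widehat{\cB\psi}(k)=-\ii\sum_{i<j}V(k_i,k_j)\,\widehat\psi(k_i+k_j,k_{\hat\imath\hat\jmath}),\qquad V(\ell,m)=\sum_ya(y)\big(\sin(\ell\cdot y)+\sin (m\cdot y)\big).
\end{equation}
Let $\ell+m=k$ in $\T$. Using representatives of $k$ and $\ell$, we can write
\[
V(\ell,m)=2\sum_ya(y)\sin\big(\tfrac12k\cdot y\big)\cos\big((\ell-\tfrac12k)\cdot y\big)\,.
\]
Together with $|k|\le|\ell|+|m|$, this gives
\begin{equation}\label{eq:V}
|V(\ell,m)|\lesssim|\w\cdot k|+\varkappa|k|\,,\qquad|V(\ell,m)-\w\cdot k|\lesssim|k|\big(|\ell|^2+|m|^2\big)\,.
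\end{equation}

We will need two bounds with polynomial dependence on the degree. The first is a planar version of the graded sector condition of \cite{SVY00}.

\begin{lemma}\label{le:apriori}
For $n\ge1$, $\varphi\in\sH_n$, $\chi\in\sH_{n+1}$, $\lambda\in(0,\frac12)$ and $y\in\supp s$,
\begin{align}
|\la\cA_+\varphi,\chi\ra|&\lesssim\sqrt{n\log(n/\lambda)}\,\nl\varphi\nl\chi\,,\label{eq:sector}\\
\|\varphi(\cdot+y)-\varphi\|&\lesssim n\,\|\varphi\|_{1,0}\,.\label{eq:shift}
\end{align}
\end{lemma}

\begin{proof}
For sites $x\ne x'$ let $h_x(x')=\big(\sum_{B\ni x,x'}\chi(B)^2\big)^{1/2}$. By the Cauchy--Schwarz inequality,
\begin{align*}
|\la\cA_+\varphi,\chi\ra|&=\Big|\sum_{\{x,x'\}}a(x'-x)\sum_{B\not\ni x,x'}\big(\varphi(B\cup x)-\varphi(B\cup x')\big)\chi(B\cup\{x,x'\})\Big|\\
&\lesssim\|\varphi\|_{1,0}\Big(\sum_x\sup h_x^2\Big)^{\frac12}.
\end{align*}
Extend $h_x$ to the site $x$ by its value at a neighbour of $x$. The neighbours of $x$ are connected to each other in $\Z^2\setminus\{x\}$, so this increases the Dirichlet form and the $\ell^2$ norm at most by a constant factor. Put $\mu=\lambda/n$. Since $\int_\T(\mu+\omega)^{-1}\dd k\lesssim\log(1/\mu)$, Fourier inversion yields
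\[
\sup h_x^2\lesssim\log(1/\mu)\Big(\mu\sum_{x'\ne x}h_x(x')^2+\sum_{x',x''\ne x}s(x''-x')\big(h_x(x')-h_x(x'')\big)^2\Big).
\]
Now $\sum_x\sum_{x'\neq x}h_x(x')^2=n(n+1)\|\chi\|^2$, and the triangle inequality in $\ell^2$ gives
\[
\big(h_x(x')-h_x(x'')\big)^2\le\sum_{B\ni x,x'}\big(\chi(B)-\chi(B^{x',x''})\big)^2 .
\]
On summing over $x$, each $B$ is counted at most $n+1$ times. This proves \eqref{eq:sector}.

For \eqref{eq:shift}, order the points $x\in B$ by decreasing $x\cdot y$, breaking ties lexicographically, and move them by $y$ one at a time. Every target site is empty when it is needed. The set obtained after $j$ moves determines $B$, since the moved points are its first $j$ points. Therefore the increment of $\varphi$ in the $j$-th move has $\ell^2$ norm $O(\|\varphi\|_{1,0})$ as a function of $B$. Summing over $j$ gives the claim.
\end{proof}

\section{Truncated Resolvent Equation}\label{se:trunc}

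In this section we pass from the variance to the resolvent, and from the resolvent to a recursion in the degree. Define
\[
q(t)=\la\sigma_0,e^{t\cL}\sigma_0\ra\,,\qquad G(\lambda)=\la\sigma_0,(\lambda-\cL)^{-1}\sigma_0\ra=\int_0^\infty e^{-\lambda t}q(t)\,\dd t\,.
\]
The function $e^{t\cL}\sigma_0$ is increasing in $\eta$, so $0\le q\le1$ by the Harris inequality. In fact $q(t)$ is the return probability of the second class particle. By stationarity, $v(t)=\frac12\int_0^t(t-r)q(r)\dd r$.

\begin{proposition}\label{pr:taub}
For all small $\lambda$ and all large $t$,
\[
0\le G(\lambda)-G(2\lambda)\lesssim\log\Lambda\,,\qquad\Big|\frac{2v(t)}t-G(1/t)\Big|\lesssim\log\log t\,.
\]
\end{proposition}

\begin{proof}
Let $u=(\lambda-\cL)^{-1}\sigma_0$, with components $u_n\in\sH_n$, $n\geq1$. In the first two steps we prove
\begin{equation}\label{eq:L2}
\lambda\|u\|^2\lesssim\log\Lambda\,.
\end{equation}

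\noindent{\bf Step 1} (large degrees). For local $f$, Lemma~\ref{le:gen} gives $\la f,(\lambda-\cL)f\ra=\sum_n\nl{f_n}^2$. This identity extends to the domain of $\cL$ by the core property. Hence, if $F\in\sH_1$ and $f=(\lambda-\cL)^{-1}F$, the Cauchy--Schwarz inequality shows
\begin{equation}\label{eq:energy}
\sum_n\nl{f_n}^2=\la f,F\ra\le\la F,(\lambda+\omega)^{-1}F\ra\,.
\end{equation}
In particular the tails $\tau_n=\sum_{j>n}\nl{u_j}^2$ satisfy $\tau_0=G(\lambda)\lesssim\Lambda$. Testing the resolvent equation against the functions $\sigma_B$, we get
\begin{equation}\label{eq:levels}
(\lambda-\cL_0)u_j-\cA_+u_{j-1}+\cA_+^*u_{j+1}=\mathbf 1_{\{j=1\}}\sigma_0\,,\qquad u_0=0\,.
\end{equation}
Multiplying by $u_j$ and summing over $j\le n$ gives $\tau_n=\la\cA_+u_n,u_{n+1}\ra$. Let $n_0=2\lceil\Lambda^2\rceil$. For $1\le n\le n_0$, \eqref{eq:sector} implies
\[
\tau_{n+1}\le\tau_n\le C\Lambda^{3/2}(\tau_{n-1}-\tau_{n+1})\,.
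\]
Thus $\tau_{n_0}\le\tau_0(1+c\Lambda^{-3/2})^{-n_0/2}\lesssim1$.

\medskip\noindent{\bf Step 2} (small degrees). Let $\Theta$ be the spectral projection of the group of lattice translations onto total momenta of squared norm at most $\lambda n_0^3$. It commutes with the resolvent and preserves the degree. By \eqref{eq:energy} with $F=\Theta\sigma_0$,
\[
\lambda\|\Theta u\|^2\le\int_{|k|^2\le\lambda n_0^3}\frac{\dd k}{\lambda+\omega(k)}\lesssim\log\Lambda\,.
\]
On the other hand, the spectral theorem and \eqref{eq:shift} give
\[
\lambda n_0^3\,\|(1-\Theta)u_n\|^2\lesssim\sum_ys(y)\|u_n(\cdot+y)-u_n\|^2\lesssim n^2\nl{u_n}^2\,.
\]
Therefore $\lambda\|(1-\Theta)u\|^2\lesssim\tau_0/n_0+\tau_{n_0}\lesssim1$, and \eqref{eq:L2} follows.

\medskip\noindent{\bf Step 3} (conclusion). By the resolvent identity, $G(\lambda)-G(2\lambda)=\lambda\la u,(2\lambda-\cL^*)^{-1}\sigma_0\ra$. The first claim follows from $q\ge0$ and from \eqref{eq:L2} for $p$ and $p(-\,\cdot)$. Since $0\le q\le1$, it implies $\int_r^{2r}q\lesssim\log\log(r+e^e)$ for all $r>0$. Finally,
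\begin{align*}
\Big|\frac{2v(t)}t-G(1/t)\Big|&\le\int_0^\infty\min\big(r/t,e^{-r/t}\big)q(r)\,\dd r\\
&\lesssim\sum_{j\in\Z}\min\big(2^j,e^{-2^j}\big)\log\log(2^jt+e^e)\lesssim\log\log t\,.\qedhere
\end{align*}
\end{proof}

We now truncate the system \eqref{eq:levels}, as in \cite{LQSY04}.

\begin{definition}
For $M\ge2$, the operators $\cT_n=\cT_n^M$ on $\sH_n$ are given by
\[
\cT_M=\lambda-\cL_0\,,\qquad\cT_n=\lambda-\cL_0+\cA_+^*\cT_{n+1}^{-1}\cA_+\quad\text{for }1\le n<M\,.
\]
\end{definition}

They are bounded and self-adjoint, and $\cT_n\ge\lambda-\cL_0$. For $n<M$ we have
\begin{equation}\label{eq:H}
\la\varphi,\cT_n\varphi\ra=\nl\varphi^2+H_n(\varphi)^2,\qquad H_n(\varphi)=\sup\big\{\la\cA_+\varphi,\chi\ra:\ \la\chi,\cT_{n+1}\chi\ra\le1\big\}.
\end{equation}

\begin{lemma}\label{le:trunc}
For every $\lambda>0$, $G(\lambda)=\lim_{M\to\infty}\la\sigma_0,(\cT_1^M)^{-1}\sigma_0\ra$.
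\end{lemma}

\begin{proof}
Let $\cL_M$ be the compression of $\cL$ to degrees at most $M$. It is bounded and dissipative, so $\|(\lambda-\cL_M)^{-1}\|\le1/\lambda$. If $f$ is local, then $(\lambda-\cL_M)^{-1}(\lambda-\cL)f=f$ for large $M$. The functions $(\lambda-\cL)f$ are dense, so the resolvents converge strongly. The components of $(\lambda-\cL_M)^{-1}\sigma_0$ solve \eqref{eq:levels} for $j\le M$, with $u_{M+1}=0$. Elimination from the top gives $u_j=\cT_j^{-1}\cA_+u_{j-1}$ for $2\le j\le M$, and $u_1=\cT_1^{-1}\sigma_0$.
\end{proof}

\section{Iterative Estimates}\label{se:iter}

We now bound the operators $\cT_n$, starting from a large degree $N$ and descending to degree $1$. We begin with the parameters.

Fix $\varepsilon\in(0,1]$. Let $N$ be an integer with
\begin{equation}\label{eq:N}
\Big|N-\frac{\log\log\Lambda}{\log(19/10)}\Big|\le1\,,\qquad\text{so that}\qquad\log\Lambda\asymp\Big(\frac{19}{10}\Big)^N.
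\end{equation}
There is such an $N$ of either parity. A degree $n\le N$ is called \emph{upper} if $N-n$ is even, and \emph{lower} otherwise. The exponents and the momentum windows are
\[
\theta_n=\frac23+\frac13\Big(-\frac12\Big)^{N-n},\qquad z_n=\exp\Big(N^3\Big(\frac74\Big)^{N-n}\Big),\qquad\Pi_n=P_{z_n}\,.
\]
Thus $\theta_N=1$ and $\theta_n=1-\theta_{n+1}/2\in[\frac12,1]$, and $\theta_n>\frac23$ in upper degrees. Let $K$ be a large constant depending only on $p$, and set
\[
\alpha_n=\begin{cases}
e^{-\varepsilon}&\text{if $n$ is lower,}\\
e^{\varepsilon}&\text{if $n$ is upper and $\varkappa=0$,}\\
e^{Kn^2}&\text{if $n$ is upper and $\varkappa=1$.}
\end{cases}
\]
The coefficients of the logarithms are defined by
\begin{equation}\label{eq:b}
b_N=e^{KN^2},\qquad b_n=\frac{\gamma}{\theta_n\alpha_{n+1}\sqrt{b_{n+1}}}\quad(0\le n<N),\qquad\gamma=\frac1{8\pi\sqrt{2Q}}\,.
\end{equation}
By induction, $|\log b_n|\lesssim N^2$ for all $n\leq N$.

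\begin{definition}
For $1\le n\le N$, the operator $\cS_n$ on $\Pi_n\sF_n$ is the Fourier multiplier
\[
\cS_n=\lambda+\omega+b_n\rL^{\theta_n}\omega^\w\,.
\]
\end{definition}

\begin{theorem}[bounds at low momenta]\label{th:iter}
There are $K=K(p)$ and $\lambda_0=\lambda_0(p,\varepsilon)>0$ such that the following holds for $\lambda<\lambda_0$, $M>N$ and $1\le n\le N$. If $n$ is lower, then
\begin{equation}\label{eq:LB}
\la\varphi,\cT_n\varphi\ra\ge\alpha_n\la\Pi_n\cE\varphi,\cS_n\Pi_n\cE\varphi\ra\qquad\text{for all }\varphi\in\sH_n\,.
\end{equation}
If $n$ is upper, then
\begin{equation}\label{eq:UB}
\la\cR\psi,\cT_n\cR\psi\ra\le\alpha_n\la\psi,\cS_n\psi\ra\qquad\text{for all }\psi\in\Pi_n\sF_n\,.
\end{equation}
\end{theorem}

The proof rests on two lemmas about $\cB$. Call a triple $(\theta,b,z)$ \emph{admissible} if $\theta\in[\frac12,1]$, if $z<\infty$ exceeds a sufficiently large constant depending on $p$, and if $z^{-1/100}\le b\le z^{1/100}$. To such a triple we associate
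\begin{equation}\label{eq:zeta}
\zeta=\frac{\mathbf 1_{\{\rL\ge z\}}}{\lambda+\omega+b\rL^\theta\omega^\w}\,,\qquad\theta'=1-\frac\theta2\,,\qquad g(u)=\frac\gamma{\theta'\sqrt b}\big(u^{\theta'}-z^{\theta'}\big)\mathbf 1_{\{u\ge z\}}\,.
\end{equation}

\begin{lemma}[Inside the window]\label{le:low}
For every admissible triple, $n\ge1$ and $\psi\in\sF_n$,
\[
\big|\la\cB\psi,\zeta\cB\psi\ra-\la\psi,g(\rL)\omega^\w\psi\ra\big|\lesssim n^4z^{-\frac1{10}}\big\la\psi,\big(g(\rL)\omega^\w+\omega\big)\psi\big\ra\,.
\]
\end{lemma}

\begin{proof}
Inserting \eqref{eq:Bhat} expresses $\la\cB\psi,\zeta\cB\psi\ra$ as a sum over two pairs $I,J\subset\{1,\dots,n+1\}$. The $\binom{n+1}2$ diagonal terms, those with $I=J$, add up to $\la\psi,\mathfrak d\psi\ra$, where
\begin{equation}\label{eq:diag}
\mathfrak d(k)=\frac12\sum_{i=1}^n\int_\T V(\ell,k_i-\ell)^2\,\zeta(\ell,k_i-\ell,k_{\hat\imath})\,\dd\ell\,.
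\end{equation}
Write $m=k_i-\ell$. By \eqref{eq:V}, $|V(\ell,m)^2-(\w\cdot k_i)^2|\lesssim|k_i|^2(|\ell|^2+|m|^2)$. Moreover $(|\ell|^2+|m|^2)\zeta\lesssim\mathbf 1_{\{|\ell|^2\le e^{-z}\}}$. Replacing $V^2$ by $(\w\cdot k_i)^2$ therefore changes $\mathfrak d$ by $O(e^{-z}\omega)$. Lemma~\ref{le:int} then gives
\[
\big|\mathfrak d-g(\rL)\omega^\w\big|\lesssim z^{-\frac1{10}}\big(g(\rL)\omega^\w+\omega\big)\,.
\]

For the off-diagonal terms we use weights as in \cite{CET23,DH24}. For $I=\{i,i'\}$ let $\Phi_I(k)=|k_i+k_{i'}|\,|\widehat\psi(k_i+k_{i'},k_{\hat I})|$. By \eqref{eq:V}, the term indexed by $I\ne J$ is at most $\frac C{(n+1)!}\int\zeta\,\Phi_I\Phi_J\,\dd k$ in absolute value. Choose $i\in I\setminus J$ and $j\in J\setminus I$. Then
\[
2\Phi_I\Phi_J\le\frac{|k_j|}{|k_i|}\Phi_I^2+\frac{|k_i|}{|k_j|}\Phi_J^2\,.
\]
The two summands are treated in the same way. In the first we integrate over $k_i$, keeping $k_i+k_{i'}$ and $k_{\hat I}$ fixed. This fixes $\Phi_I$ and $k_j$. With $\beta=bz^\theta\ge z^{49/100}$ we have $\zeta\lesssim(|k_j|^2+|k_i|^2+\beta(\w\cdot k_i)^2)^{-1}$. In polar coordinates,
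\[
\int_\T\frac{|k_j|}{|k_i|}\,\zeta\,\dd k_i\lesssim\int_0^{2\pi}\!\!\int_0^\infty\frac{|k_j|\,\dd r\,\dd\vartheta}{|k_j|^2+r^2(1+\beta\cos^2\vartheta)}=\frac\pi2\int_0^{2\pi}\frac{\dd\vartheta}{\sqrt{1+\beta\cos^2\vartheta}}\lesssim\beta^{-\frac14}\le z^{-\frac1{10}}.
\]
Hence each of the $O(n^4)$ off-diagonal terms is $O(z^{-1/10}\la\psi,\omega\psi\ra)$.
\end{proof}

\begin{lemma}[Outside the window]\label{le:high}
For $z\in[1,\infty]$, $n\ge1$ and $\psi\in P_1\sF_n$,
\[
\big\la\cB\psi,(1-P_z)(\lambda+\omega)^{-1}\cB\psi\big\ra\lesssim n^2\big\la\psi,\big((z\wedge\rL)\,\omega^\w+\varkappa\,\omega\big)\psi\big\ra\,.
\]
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality in \eqref{eq:Bhat}, the left-hand side is at most $n^2$ times its diagonal part. The latter is given by \eqref{eq:diag} with $(1-P_z)(\lambda+\omega)^{-1}$ in place of $\zeta$. At $(\ell,m,k_{\hat\imath})$ with $\ell+m=k_i$, this multiplier is at most
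\[
C\big(e^{-(z\wedge\rL(k))}+|\ell|^2+|m|^2\big)^{-1}.
\]
By the first bound in \eqref{eq:V} if $\varkappa=0$, and by the second if $\varkappa=1$,
\[
V(\ell,m)^2\lesssim(\w\cdot k_i)^2+\varkappa|k_i|^2\big(|\ell|^2+|m|^2\big)\,.
\]
Since $z\wedge\rL(k)\ge1$, the integral over $\ell$ is $O\big((z\wedge\rL(k))(\w\cdot k_i)^2+\varkappa|k_i|^2\big)$.
\end{proof}

Theorem~\ref{th:iter} is proved by downward induction on $n$. We write $\oo$ for any non-negative quantity bounded by $\exp(CN^2-cN^3)$, with constants that do not depend on $n$, $M$ or the functions involved. Square roots of such quantities, and their products with $e^{CN^2}$, are of the same type. For each fixed $c>0$ we have $z_n^{-c}=\oo$.

Both halves of the induction use the following consequence of Lemma~\ref{le:low}. For $\psi\in\sF_n$ set
\[
W_n(\psi)=\la\Pi_n\psi,b_n\rL^{\theta_n}\omega^\w\Pi_n\psi\ra\,,\qquad Z_n(\psi)=\alpha_{n+1}^{-1}\la\cB\psi,\cS_{n+1}^{-1}\Pi_{n+1}\cB\psi\ra\,,
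\]
the latter for $n<N$. For small $\lambda$ the triple $(\theta_{n+1},b_{n+1},z_{n+1})$ is admissible. By \eqref{eq:b}, the corresponding function $g$ satisfies $g(u)/\alpha_{n+1}=b_n(u^{\theta_n}-z_{n+1}^{\theta_n})$ for $u\ge z_{n+1}$. As $z_{n+1}=z_n^{4/7}$, this lies between $(1-\oo)b_nu^{\theta_n}$ and $b_nu^{\theta_n}$ for $u\ge z_n$. Using also $g\ge0$, we obtain
\begin{align}
Z_n(\psi)&\ge(1-\oo)W_n(\psi)-\oo\nl\psi^2&&\text{for all }\psi\in\sF_n\,,\label{eq:Zlow}\\
Z_n(\psi)&\le(1+\oo)W_n(\psi)+\oo\nl\psi^2&&\text{for all }\psi\in\Pi_n\sF_n\,.\label{eq:Zup}
\end{align}

\begin{proof}[Proof of Theorem~\ref{th:iter}, inequality \eqref{eq:LB}]
Let $n$ be lower, and assume \eqref{eq:UB} in degree $n+1$. Given $\varphi\in\sH_n$, put $\psi=\cE\varphi$. By Lemma~\ref{le:ext}, $\cR\psi=\varphi$ and $\nl\psi\le e^{Cn^2}\nl\varphi$. Consider the test function
\[
\Psi=\alpha_{n+1}^{-1}\cS_{n+1}^{-1}\Pi_{n+1}\cB\psi\,,\qquad\text{for which}\qquad\la\cB\psi,\Psi\ra=\alpha_{n+1}\la\Psi,\cS_{n+1}\Psi\ra=Z_n(\psi)\,.
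\]
The induction hypothesis gives $\la\cR\Psi,\cT_{n+1}\cR\Psi\ra\le Z_n(\psi)$. Also $\nl\Psi^2\le Z_n(\psi)$, because $\alpha_{n+1}\ge1$. By Lemma~\ref{le:core}(ii) and \eqref{eq:H},
\[
Z_n(\psi)\le\la\cA_+\varphi,\cR\Psi\ra+\oo\nl\varphi\nl\Psi\le\big(H_n(\varphi)+\oo\nl\varphi\big)Z_n(\psi)^{\frac12}.
\]
Combined with \eqref{eq:Zlow}, this shows
\begin{equation}\label{eq:LB1}
W_n(\psi)\le(1+\oo)H_n(\varphi)^2+\oo\nl\varphi^2\,.
\end{equation}
Next, Lemma~\ref{le:core}(i) and the fact that $\cR$ is a contraction give
\begin{align*}
\nl{\Pi_n\psi}^2=\la\psi,(\lambda+\omega)\Pi_n\psi\ra&\le\la\varphi,(\lambda-\cL_0)\cR\Pi_n\psi\ra+\oo\nl\varphi\nl{\Pi_n\psi}\\
&\le(1+\oo)\nl\varphi\nl{\Pi_n\psi}\,.
\end{align*}
From this and \eqref{eq:LB1} we conclude that
\[
\la\Pi_n\psi,\cS_n\Pi_n\psi\ra=\nl{\Pi_n\psi}^2+W_n(\psi)\le(1+\oo)\la\varphi,\cT_n\varphi\ra\,.
\]
For small $\lambda$ we have $1+\oo\le e^\varepsilon$, which is \eqref{eq:LB}.
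\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:iter}, inequality \eqref{eq:UB}]
Let $n$ be upper. If $n<N$, assume \eqref{eq:LB} in degree $n+1$. The case $n=N$ starts the induction, and there we set $z_{N+1}=\infty$ and $\Pi_{N+1}=0$.

Let $\psi\in\Pi_n\sF_n$, let $\chi\in\sH_{n+1}$ satisfy $\la\chi,\cT_{n+1}\chi\ra\le1$, and put $\Psi=\cE\chi$. Then $\nl\chi\le1$, so $\nl\Psi\le e^{Cn^2}$ by Lemma~\ref{le:ext}. Lemmas~\ref{le:core}(ii) and~\ref{le:high} give
\begin{equation}\label{eq:UB1}
\begin{split}
\la\cA_+\cR\psi,\chi\ra&\le\la\cB\psi,\Pi_{n+1}\Psi\ra+\la\cB\psi,(1-\Pi_{n+1})\Psi\ra+\oo\nl\psi\\
&\le\la\cB\psi,\Pi_{n+1}\Psi\ra+e^{C_1n^2}\big\la\psi,(z_{n+1}\wedge\rL)\omega^\w\psi\big\ra^{\frac12}+\big(\varkappa e^{C_1n^2}+\oo\big)\nl\psi\,,
\end{split}
\end{equation}
where $C_1$ does not depend on $K$. We fix $K=2C_1+3$.

We claim that the first two terms in the last line add up to at most $(1+\oo)W_n(\psi)^{1/2}+\oo\nl\psi$. If $n=N$, the first term vanishes, and the second is at most $W_N(\psi)^{1/2}$ because $\theta_N=1$ and $b_N=e^{KN^2}$. Let $n<N$. The induction hypothesis says that $\alpha_{n+1}\la\Pi_{n+1}\Psi,\cS_{n+1}\Pi_{n+1}\Psi\ra\le1$. The first term is thus at most $Z_n(\psi)^{1/2}$, to which we apply \eqref{eq:Zup}. On the Fourier support of $\psi$ we have $\rL^{\theta_n}\ge z_n^{2/3}$, and therefore
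\[
z_{n+1}=z_n^{4/7}\le z_n^{-2/21}\,\rL^{\theta_n}\le\oo\,b_n\rL^{\theta_n}.
\]
So the second term is at most $\oo\,W_n(\psi)^{1/2}$, and the claim follows.

Taking the supremum over $\chi$ in \eqref{eq:UB1}, we arrive at
\[
H_n(\cR\psi)\le(1+\oo)W_n(\psi)^{\frac12}+\big(\varkappa e^{C_1n^2}+\oo\big)\nl\psi\,.
\]
Insert this in \eqref{eq:H} and use $\nl{\cR\psi}\le\nl\psi$. For small $\lambda$, the result is that $\la\cR\psi,\cT_n\cR\psi\ra$ is bounded by $(1+\oo)\la\psi,\cS_n\psi\ra$ if $\varkappa=0$, and by $9e^{2C_1n^2}\la\psi,\cS_n\psi\ra$ if $\varkappa=1$. In both cases the factor is at most $\alpha_n$.
\end{proof}

\section{Proof of the main theorems}\label{se:main}

The variance is obtained from the case $n=1$ of Theorem~\ref{th:iter}.

\begin{proof}[Proof of Theorem~\ref{th:var}]
Fix $\varepsilon$ and let $\lambda\to0$. Since $\frac74<\frac{19}{10}<2$, the choice \eqref{eq:N} gives
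\begin{equation}\label{eq:race}
z_1=\Lambda^{o(1)}\,,\qquad\Lambda^{\theta_0}=\Lambda^{\frac23}\exp\big(O(2^{-N}\log\Lambda)\big)=(1+o(1))\Lambda^{\frac23}\,.
\end{equation}
We solve the recursion \eqref{eq:b} and use $|\theta_n-\frac23|\le2^{n-N}$:
\begin{align*}
\log b_0&=\sum_{n=0}^{N-1}\Big(-\frac12\Big)^n\log\frac\gamma{\theta_n\alpha_{n+1}}+\Big(-\frac12\Big)^NKN^2\\
&=\frac23\log\frac{3\gamma}2-\sum_{n=0}^{N-1}\Big(-\frac12\Big)^n\log\alpha_{n+1}+o(1)\,.
\end{align*}
The last sum is $O(1)$ for every $p$, so $b_0\asymp1$. For uniaxial $p$ its absolute value is at most $2\varepsilon$.

The Fourier transform of $\sigma_0\in\sH_1=\sF_1$ is the constant $1$. By Lemma~\ref{le:int} and \eqref{eq:race},
\[
J:=\alpha_1^{-1}\la\sigma_0,\cS_1^{-1}\Pi_1\sigma_0\ra=(4+o(1))\,b_0\,\Lambda^{\frac23}.
\]
For $M>N$ let
\[
G_M:=\la\sigma_0,\cT_1^{-1}\sigma_0\ra=\sup_{\varphi\ne0}\frac{\la\sigma_0,\varphi\ra^2}{\la\varphi,\cT_1\varphi\ra}\,.
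\]
Take $N$ odd, so that the degree $1$ is upper. The choice $\varphi=\cS_1^{-1}\Pi_1\sigma_0$ and \eqref{eq:UB} give $G_M\ge J$. Now take $N$ even, so that the degree $1$ is lower. Splitting $\varphi=\Pi_1\varphi+(1-\Pi_1)\varphi$ and using \eqref{eq:LB} and $\cT_1\ge\lambda+\omega$, we find
\[
G_M^{\frac12}\le J^{\frac12}+\Big(\int_{\{\rL<z_1\}}\frac{\dd k}{\lambda+\omega(k)}\Big)^{\frac12}\le J^{\frac12}+Cz_1^{\frac12}=(1+o(1))J^{\frac12}.
\]
Neither bound depends on $M$, so by Lemma~\ref{le:trunc} both hold for $G(\lambda)$. This proves $G(\lambda)\asymp\Lambda^{2/3}$ for small $\lambda$. For uniaxial $p$ we let $\varepsilon\to0$ after $\lambda\to0$, and obtain
\[
\lim_{\lambda\to0}\Lambda^{-\frac23}G(\lambda)=4\Big(\frac{3\gamma}2\Big)^{\frac23}=\frac12\Big(\frac9{\pi^2Q}\Big)^{\frac13}.
\]
Proposition~\ref{pr:taub} now gives both assertions for large $t$. The two-sided bound extends to all $t\ge2$, since $v$ is continuous and positive.
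\end{proof}

For the invariance principle we need two more lemmas. The argument for the first one goes back to \cite{Kip86,Set00}.

\begin{lemma}\label{le:assoc}
Let $F$ be a bounded non-decreasing function of finitely many increments of $\Gamma$ over subintervals of $[0,t]$, and let $F'$ be such a function of increments over subintervals of $[t,\infty)$. Then $\Cov(F,F')\ge0$.
\end{lemma}

\begin{proof}
Given $\eta_t$, the variables $F$ and $F'$ are independent. The order preserving coupling, applied to the process and to its time reversal, shows that $\mathbf E[F'|\eta_t]$ and $\mathbf E[F|\eta_t]$ are non-decreasing in $\eta_t$. They are positively correlated by the Harris inequality for the product measure $\nu$.
\end{proof}

\begin{lemma}\label{le:four}
For $t\ge2$, $\mathbf E\,\Gamma_t^4\lesssim(t\log t)^2$.
\end{lemma}

\begin{proof}
We use the classical forward-backward martingale decomposition. Let $\varphi=(t^{-1}-\cL_0)^{-1}\sigma_0=\sum_x\varphi(x)\sigma_x$. The coefficients are the Green function of a killed random walk, so they are summable, and
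\begin{equation}\label{eq:green}
t^{-1}\|\varphi\|^2+\|\varphi\|_{1,0}^2=\int_\T\frac{\dd k}{t^{-1}+\omega(k)}\lesssim\log t\,.
\end{equation}
Let $\mathcal M$ and $\mathcal M^*$ be the Dynkin martingales of $\varphi$ for the process on $[0,t]$ and for its time reversal. Since $\cL+\cL^*=2\cL_0$,
\[
2\Gamma_t=\frac1t\int_0^t\varphi(\eta_r)\,\dd r+\frac12\big(\mathcal M_t+\mathcal M^*_t\big)\,.
\]
By Khintchine's inequality and \eqref{eq:green}, the first term has fourth moment $O((t\log t)^2)$. An exchange of $x$ and $y$ changes $\varphi(\eta)$ by at most $2|\varphi(x)-\varphi(y)|$. By \eqref{eq:green}, both martingales therefore have predictable bracket at most $Ct\log t$ and squared jumps at most $C\log t$. The Burkholder--Rosenthal inequality gives the same bound for their fourth moments.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:clt}]
In this proof constants may also depend on the chosen times and on $f$. By Proposition~\ref{pr:taub}, $v(r)/r-v(T)/T=O((\log\log T)^2)$ for $T(\log T)^{-2}\le r\le T\log T$. With Theorem~\ref{th:var} it follows that, uniformly in this range,
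\begin{equation}\label{eq:slow}
\frac{v(r)}{v(T)}=(1+o(1))\frac rT\,.
\end{equation}

\noindent{\bf Step 1} (finite dimensional distributions). Fix $0=t_0<\dots<t_m$ and $\xi_1,\dots,\xi_m\in\mathbb R$, and let $\xi=\max_i|\xi_i|$. Cut each interval $[Tt_{i-1},Tt_i]$ into $n=\lceil\log T\rceil$ equal blocks. Let $Y_1,\dots,Y_{mn}$ be the successive increments of $\Gamma/\sqrt{v(T)}$ over these blocks. Set $c_j=\xi_i$ if the $j$-th block lies in the $i$-th interval.

We use the domination argument of \cite{New80}. Fix $j$. Let $F$ be the cosine or sine of $\sum_{r<j}c_rY_r$, and $F'$ the cosine or sine of $c_jY_j$. With $U=\xi\sum_{r<j}Y_r$ and $U'=\xi Y_j$, the functions $U\pm F$ and $U'\pm F'$ are non-decreasing in the increments, and they are bounded for fixed $T$. Applying Lemma~\ref{le:assoc} to the four combinations of signs gives $|\Cov(F,F')|\le\Cov(U,U')$. Splitting off one factor at a time, we get
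\begin{align*}
\Big|\mathbf E\,e^{\ii\sum_jc_jY_j}-\prod_j\mathbf E\,e^{\ii c_jY_j}\Big|&\le4\xi^2\sum_{r<j}\Cov(Y_r,Y_j)\\
&=2\xi^2\Big(\frac{v(Tt_m)}{v(T)}-\sum_{i=1}^m\frac{n\,v\big(T(t_i-t_{i-1})/n\big)}{v(T)}\Big).
\end{align*}
This tends to $0$ by \eqref{eq:slow}, so the $Y_j$ may be replaced by independent copies. Again by \eqref{eq:slow}, $\sum_jc_j^2\Var Y_j\to\sum_i\xi_i^2(t_i-t_{i-1})$. Lemma~\ref{le:four} and the lower bound of Theorem~\ref{th:var} give
\[
\sum_j\mathbf E\,Y_j^4\lesssim n\,\frac{(T/n)^2(\log T)^2}{T^2(\log T)^{4/3}}\lesssim(\log T)^{-\frac13}.
\]
By Lyapunov's theorem, the finite dimensional distributions converge to those of Brownian motion.

\medskip\noindent{\bf Step 2} (tightness). We recall the maximal inequality of \cite{NW82}. Let $x>0$ and $0=r_0<\dots<r_m=t$, and let $I_j$ be the indicator of $\{\max_{i\le j}\Gamma_{r_i}>x\}$. Then
\[
xI_m\le\sum_{j=1}^m\Gamma_{r_j}(I_j-I_{j-1})=\Gamma_tI_m-\sum_{j=0}^{m-1}(\Gamma_{r_{j+1}}-\Gamma_{r_j})I_j\,.
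\]
Each term of the last sum has non-negative mean by Lemma~\ref{le:assoc}. Hence
\[
x\,\mathbf EI_m\le\mathbf E[\Gamma_tI_m]\le\mathbf E[\Gamma_t;\Gamma_t>x/2]+\tfrac x2\,\mathbf EI_m\,.
\]
The same argument applies to $-\Gamma$. Refining the partition, we obtain
\[
\mathbf P\Big(\sup_{r\le t}|\Gamma_r|>x\Big)\le\frac2x\,\mathbf E\big[|\Gamma_t|;\,|\Gamma_t|>x/2\big]\,.
\]
For fixed $\delta>0$, the variables $\Gamma_{\delta T}/\sqrt{v(T)}$ are bounded in $L^2$ and converge in law to $B_\delta$. Thus
\[
\limsup_{T\to\infty}\mathbf P\Big(\sup_{r\le\delta T}|\Gamma_r|>x\sqrt{v(T)}\Big)\le\frac2x\,\mathbb E\big[|B_\delta|;\,|B_\delta|>x/2\big]\,,
\]
and the right-hand side is $o(\delta)$ as $\delta\to0$. Since $\Gamma$ has stationary increments, this proves tightness.

\medskip\noindent{\bf Step 3} (local functions). The reduction is standard, see \cite{SX96,Set00}. The function $h=f-\frac12\bar f'(\frac12)\sigma_0$ is a finite linear combination of differences $\sigma_x-\sigma_0$ and of products $\sigma_B$ with $|B|\ge2$. Let $\varphi$ be a local function with components $\varphi_n$. Summing along a path gives $|\varphi_1(x)-\varphi_1(0)|\le C_x\|\varphi_1\|_{1,0}$. For $|B|=n\ge2$, the integrability of $1/\omega$ on $\T^n$ and Lemma~\ref{le:ext} give $|\varphi_n(B)|\le C_n\|\varphi_n\|_{1,0}$. So there is $A<\infty$ such that $\la h,\varphi\ra^2\le A\la\varphi,-\cL\varphi\ra$ for all local $\varphi$. By \cite[Lemma 2.4]{KLO12}, this bound implies
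\[
\mathbf E\sup_{t\le T}\Big(\int_0^th(\eta_r)\,\dd r\Big)^2\le CAT\qquad\text{for all }T>0\,.
\]
As $T=o(v(T))$, the contribution of $h$ vanishes in $L^2$, uniformly on compact time intervals.
\end{proof}

\appendix

\section{Replacement Lemmas}\label{ap:repl}

The first two lemmas of this appendix compare $\sH_n$ with $\sF_n$. The use of extension maps for this purpose goes back at least to \cite{LQSY04}. The third lemma evaluates the integral arising from the diagonal terms.

\begin{lemma}[Extension]\label{le:ext}
There is a linear map $\cE:\sH_n\to\sF_n$ with $\cR\cE\varphi=\varphi$ and $\nl{\cE\varphi}\le e^{Cn^2}\nl\varphi$ for all $\lambda\ge0$.
\end{lemma}

\begin{proof}
Given $x\in(\Z^2)^n$, define $\iota(x)\in\mathcal X_n$ recursively: $\iota(x)_i$ is the first site in the sequence $x_i,\,x_i+(1,0),\,x_i+(2,0),\dots$ which differs from $\iota(x)_1,\dots,\iota(x)_{i-1}$. Then $\iota$ is the identity on $\mathcal X_n$, $|\iota(x)_i-x_i|<n$, and each point has at most $n^n$ preimages. Let $\cE\varphi$ be the symmetrisation of $\varphi\circ\iota$. Symmetrising does not increase \eqref{eq:dir}, and $\|\varphi\circ\iota\|^2\le n^n\|\varphi\|^2$. It remains to bound the gradients of $\varphi\circ\iota$.

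Let $x'$ be obtained from $x$ by moving one coordinate to a neighbour. For each $i$, join $\iota(x)_i$ to $\iota(x')_i$ by a path of $O(n)$ steps between neighbours. The union of these paths is a graph with $O(n^2)$ vertices, and each of its components contains as many points of $\iota(x)$ as of $\iota(x')$. Any permutation of a connected graph with $m$ vertices is a product of at most $m^2$ transpositions along edges. The set $\iota(x)$ can therefore be turned into the set $\iota(x')$ by $O(n^4)$ exclusion moves inside this graph. Consequently $(\varphi(\iota(x))-\varphi(\iota(x')))^2$ is at most $Cn^4$ times the sum of the squared increments of $\varphi$ along these moves.

If a move starting from a set $B$ is used, then every $x_i$ lies within distance $Cn^2$ of $B$. So a given move is used for at most $(Cn^5)^n$ points $x$, for $O(n)$ points $x'$ given $x$, and $O(n^4)$ times given $(x,x')$. The product of all these factors is at most $e^{Cn^2}$.
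\end{proof}

\begin{lemma}[Removing the constraint]\label{le:core}
Let $z\ge1$, $\psi,\psi'\in\sF_n$ and $\Psi\in\sF_{n+1}$.
\begin{enumerate}
\item[(i)] If $\psi'=P_z\psi'$, then
\[
\big|\la\cR\psi,(\lambda-\cL_0)\cR\psi'\ra-\la\psi,(\lambda+\omega)\psi'\ra\big|\lesssim n\,e^{-z/2}\nl\psi\nl{\psi'}\,.
\]
\item[(ii)] If $\psi=P_z\psi$ or $\Psi=P_z\Psi$, then
\[
\big|\la\cA_+\cR\psi,\cR\Psi\ra-\la\cB\psi,\Psi\ra\big|\lesssim n^4e^{-z/2}\nl\psi\nl\Psi\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We start with two trace inequalities. Let $f$ be a square summable function of several lattice variables, not necessarily symmetric. Put $\epsilon_f=e^{-z}$ if $\widehat f$ is supported in $\{|k|^2\le e^{-z}\}$, and $\epsilon_f=1$ otherwise. For $r\ne r'$ and $y\in\Z^2$,
\begin{equation}\label{eq:tr1}
\sum_{x:\,x_r=x_{r'}+y}f(x)^2\lesssim\epsilon_f\sum_xf(x)^2\,.
\end{equation}
Indeed, once all variables but $x_r$ are frozen, the left-hand side is a single squared value, which we bound by Fourier inversion in $x_r$ and the Cauchy--Schwarz inequality. Next, for $j\ne r$ and $i,r'\notin\{j,r\}$,
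\begin{equation}\label{eq:tr2}
\sum_{x:\,x_j=x_i+y,\ x_r=x_{r'}}f(x)^2\lesssim\epsilon_f\int\omega\,|\widehat f|^2\,\dd k\,.
\end{equation}
Here we freeze all variables but $x_j$ and $x_r$ and argue in the same way with the weight $\omega(k_j,k_r)$. The four-dimensional integral of $1/\omega(k_j,k_r)$ is finite, and its part over $|k_j|^2+|k_r|^2\le e^{-z}$ is $O(e^{-z})$.

(i) The difference consists of those terms in the polarised form of \eqref{eq:dir} which involve a point outside $\mathcal X_n$. For given $i$ and $y$, such terms only occur if $x_r-x_{r'}\in\{0,\pm y\}$ for some $r\ne r'$. There are $O(n^2)$ such conditions. The claim follows from the Cauchy--Schwarz inequality and \eqref{eq:tr1}, applied to $\psi'$ and $\nabla_{i,y}\psi'$.

(ii) Since $\cA_+\cR=\cR\cB$, we have to bound $\frac1{(n+1)!}\sum_{x\notin\mathcal X_{n+1}}|\cB\psi(x)\Psi(x)|$. The summand of \eqref{eq:B} is symmetric in $i$ and $j$, and vanishes unless $y=x_j-x_i\in\supp a$. In that case $x_i\ne x_j$, so $x\notin\mathcal X_{n+1}$ forces $x_r=x_{r'}$ for some $r\notin\{i,j\}$ and $r'\ne r$. After exchanging the names of $i$ and $j$ if necessary, we have $r'\ne j$.

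Fix such $i,j,r,r'$ and $y$. On the set $\{x_j=x_i+y,\ x_r=x_{r'}\}$, the symmetry of $\psi$ gives $\psi(x_{\hat\imath})-\psi(x_{\hat\jmath})=\nabla_{i,y}\psi(x_{\hat\jmath})$, where the gradient acts on the variable $x_i$. Moreover $x\mapsto x_{\hat\jmath}$ maps this set bijectively onto $\{x_r=x_{r'}\}$. Apply the Cauchy--Schwarz inequality, then \eqref{eq:tr1} to $\nabla_{i,y}\psi$ and \eqref{eq:tr2} to $\Psi$. The contribution of this set is at most $C\sqrt{\epsilon_\psi\epsilon_\Psi}\,\nl\psi\nl\Psi$. There are $O(n^4)$ choices of $i,j,r,r',y$, and $\epsilon_\psi\epsilon_\Psi\le e^{-z}$.
\end{proof}

\begin{lemma}[The diagonal integral]\label{le:int}
Let $(\theta,b,z)$ be admissible, and let $\zeta$ and $g$ be as in \eqref{eq:zeta}. Uniformly in $\lambda$, $n\ge1$ and $k\in\T^n$,
\begin{align*}
\Big|\int_\T\zeta(\ell,k_1-\ell,k_{2:n})\,\dd\ell-2g(\rL(k))\Big|&\lesssim z^{-\frac1{10}}\big(1+g(\rL(k))\big)\,,\\
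\Big|\int_\T\zeta(\ell)\,\dd\ell-4g(\Lambda)\Big|&\lesssim z^{-\frac1{10}}\big(1+g(\Lambda)\big)\,.
\end{align*}
\end{lemma}

\begin{proof}
Let $k'$ denote the argument of $\zeta$. For the first integral put $j=2$ and $\varrho^2=\lambda+|k|^2$, and for the second put $j=1$ and $\varrho^2=\lambda$. With $L=-\log\varrho^2$, we must compare the integral with $\frac4jg(L)$. In both cases
\[
\tfrac13\big(\varrho^2+|\ell|^2\big)\le\lambda+|k'|^2\le3\big(\varrho^2+|\ell|^2\big)\,.
\]
If $L<z-2$, both the integral and $g(L)$ vanish, so assume $L\ge z-2$. All momenta that contribute are then small and can be added as vectors in $\mathbb R^2$. We use twice that, for a positive definite matrix $D$ and $e_\vartheta=(\cos\vartheta,\sin\vartheta)$,
\begin{equation}\label{eq:ang}
\int_0^{2\pi}\frac{\dd\vartheta}{e_\vartheta\cdot De_\vartheta}=\frac{2\pi}{\sqrt{\det D}}\,.
\end{equation}

\noindent{\bf Step 1} ($|\ell|\le L^2\varrho$). Here $\rL(k')\ge L/2$, so $\zeta(k')\lesssim(\varrho^2+|\ell|^2+bL^\theta(\w\cdot\ell)^2)^{-1}$. By \eqref{eq:ang}, this region contributes at most
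\[
\frac C{\sqrt{bL^\theta}}\int_0^{L^2\varrho}\frac{\dd r}{\sqrt{\varrho^2+r^2}}\lesssim\frac{\log L}{\sqrt{bL^\theta}}\lesssim z^{-\frac1{10}}.
\]

\noindent{\bf Step 2} ($|\ell|>L^2\varrho$). Put $u=-\log|\ell|^2$, so that this region is $\{u<L-4\log L\}$. The integrand vanishes for $u<z$. For $u\ge z$ we have, uniformly in $n$,
\begin{gather*}
\lambda+|k'|^2=j|\ell|^2\big(1+O(L^{-2})\big),\qquad\omega^\w(k')=j(\w\cdot\ell)^2+O\big(L^{-2}|\ell|^2\big),\\
\lambda+\omega(k')=\tfrac j2\,\ell\cdot D_0\ell\,\big(1+O(L^{-2}+e^{-z})\big).
\end{gather*}
In particular $|\rL(k')-u|\le1$, and the indicator in $\zeta$ equals $1$ for $u\ge z+1$. Since $bu^\theta L^{-2}\le b/L\lesssim z^{-1/2}$, the denominator of $\zeta(k')$ equals
\[
\big(1+O(z^{-\frac12})\big)\,\tfrac j2\,\ell\cdot D(u)\ell\,,\qquad D(u)=D_0+2bu^\theta\,\w\w^{\mathsf T}.
\]
Furthermore $\det D(u)=\det D_0+2bQu^\theta=2bQu^\theta(1+O(z^{-1/10}))$. In polar coordinates the Haar probability measure satisfies $\dd\ell/|\ell|^2=\dd u\,\dd\vartheta/(8\pi^2)$. By \eqref{eq:ang}, and up to factors $1+O(z^{-1/10})$, the contribution of the region therefore lies between the integrals of
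\[
\frac1{2\pi j\sqrt{2bQu^\theta}}=\frac4j\,\frac\gamma{\sqrt b}\,u^{-\theta/2}
\]
over the possibly empty intervals $[z+1,L-4\log L]$ and $[z,L-4\log L]$. The integral of the same function over $[z,L]$ is $\frac4jg(L)$. The missing pieces are contained in $[z,z+1]\cup[L-4\log L,L]$, and they contribute at most
\[
Cb^{-\frac12}\big(z^{-\frac14}+L^{-\frac14}\log L\big)\lesssim z^{-\frac1{10}}.\qedhere
\]
\end{proof}

\section{Heuristic Derivation of the Constant}\label{ap:heur}

This appendix is a consistency check and is not rigorous. Let $p$ be uniaxial and let $D_\perp=Q/|\w|^2$. By \cite[Theorem 1.2]{Mou26} at density $\frac12$, the second class particle has variance $tD_\perp$ orthogonally to $\w$. Along $\w$ its variance is asymptotic to $D_\parallel\,t(\log t)^{2/3}$, where
\[
D_\parallel=\Big(\frac3{8\pi}\Big)^{\frac23}|\w|^{\frac43}D_\perp^{-\frac13}\,.
\]
If this particle obeyed a Gaussian local limit theorem, we would have
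\[
q(t)\approx\frac1{2\pi t\sqrt{D_\parallel D_\perp}\,(\log t)^{1/3}}\,,\qquad v(t)\approx\frac t2\int_0^tq(r)\,\dd r\approx\frac{3\,t(\log t)^{2/3}}{8\pi\sqrt{D_\parallel D_\perp}}\,.
\]
Since $D_\parallel D_\perp=(3Q/8\pi)^{2/3}$, the prefactor is the one in \eqref{eq:const}. Theorem~\ref{th:var} thus confirms a time-integrated form of this local limit theorem at the origin. We do not prove the pointwise statement.

\end{document}
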